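# A short proof of dimension drop for finite range random walks on Fuchsian Schottky groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** García and Lessa proved that the harmonic measure of a finite range random walk on a two-generator Schottky group has smaller dimension than the limit set, under a combinatorial condition on the support of the walk. We give a short elementary proof that needs no such condition and works for any number of generators. The resulting gap depends only on the group and the range of the walk. The proof compares two matrices of cylinder masses, one singular and one invertible.

## 1. Introduction

Let $\Gamma$ be a Schottky group of isometries of the Poincaré disc $\mathbb D$, free on $d\ge2$ generators $a,b,\dots$. The generators and their inverses are called *letters*. As in [GL], "Schottky" means that there are half-planes $H_x$, one for each letter, with disjoint closures in $\overline{\mathbb D}$, such that $xH_y\subset H_x$ whenever $y\neq x^{-1}$. We identify elements of $\Gamma$ with reduced words, and write $|w|$ for word length and $e$ for the empty word. Let $\Lambda\subset S^1$ be the limit set and $\delta=\dim\Lambda$ its Hausdorff dimension.

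Let $\mu$ be a finitely supported probability whose support generates $\Gamma$ as a semigroup, and let $\nu$ be its harmonic (stationary) measure. The dimension $\dim\nu$ is the infimum of the Hausdorff dimensions of Borel sets of full $\nu$-measure. We use the Euclidean metric on $S^1$, which is bi-Lipschitz to every visual metric.

### Previous results

García and Lessa conjectured that $\dim\nu<\dim\Lambda$ always holds. Their main theorem is the following case.

**Theorem (García–Lessa [GL]).** *Suppose that $d=2$ and that exactly one prefix of the words in $\operatorname{supp}\mu$ ends in the letter $a$. Then $\dim\nu<\dim\Lambda$.*

Their proof, the only one I know of, has four ingredients:

1. a hidden Markov model for $\nu$, built from two auxiliary chains on a graph of prefixes;
2. Ledrappier's theorem that $\nu$ is equivalent to a Gibbs measure;
3. uniqueness of equilibrium states and the dimension formula for Gibbs measures;
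4. a strict inequality between translation lengths.

They remark that removing the condition on the support seems to require new ideas.

In 2026, Bénard [Be] and Kosenko–Tiozzo [KT] proved the related singularity conjecture for cocompact Fuchsian groups. Bogachev [Bog] extended it to cocompact Kleinian groups and certain other lattices. That conjecture compares $\nu$ with Lebesgue measure, for which a Schottky limit set is already null, so it does not imply the theorem above. The proof in [KT] relies on a rigidity theorem for the Green function, the Martin and Naïm kernels, and ergodicity of the geodesic flow. The proof in [Be] relies on winding limit laws and twisted cohomology.

### What is new

**Theorem 1.** *For every Schottky group $\Gamma$ and every $R\geq1$ there is $s<\dim\Lambda$ with the following property. If $\operatorname{supp}\mu$ generates $\Gamma$ as a semigroup and consists of words of length at most $R$, then $\dim\nu\le s$.*

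This contains the García–Lessa theorem and proves their conjecture for all Fuchsian Schottky groups, with a uniform gap. The proof uses none of the tools listed above. Beyond the three classical facts recalled in Section 2, it needs one stopping time, the identity theorem for analytic functions, Cauchy–Schwarz and Borel–Cantelli.

Let $[w]\subset\Lambda$ be the cylinder of infinite reduced words beginning with $w$. Define the **rank** of a Borel probability measure $\nu$ on $\Lambda$ to be the rank of the infinite matrix
$$
\big(\nu[uv]\big)_{u,v},\qquad u\text{ not ending in }a^{-1},\quad v\text{ beginning with }a .
$$
The rank of a harmonic measure is bounded in terms of $d$ and $R$ (Lemma 3). Theorem 1 therefore follows from a statement that involves no random walk.

**Theorem 2.** *For every Schottky group $\Gamma$ and every integer $r\geq1$ there is $s<\dim\Lambda$ such that every probability measure on $\Lambda$ of rank at most $r$ has dimension at most $s$.*

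### Sources of the ideas

Describing finite range walks on free groups by finite matrices goes back to Derriennic [D] and Lalley [L]. Rank is a classical invariant of hidden Markov processes [Gi]. Kosenko and Tiozzo [KT] contrast a random walk kernel, which factors through a separating set, with a geometric kernel, which does not. Lemmas 3 and 4 are a finite-dimensional form of that contrast. The passage from a discrepancy at every scale to a dimension bound follows Bourgain's method for classical harmonic measure [Bou]. Theorem 2 is similar in spirit to the dimension gap of Kifer, Peres and Weiss for continued fractions [KPW].

## 2. Classical background

The group $\Gamma$ is discrete by ping-pong. It has no parabolics, because a cyclically reduced word $x\cdots y$ fixes a point in each of the disjoint arcs at infinity of $H_x$ and $H_{y^{-1}}$. Being finitely generated, it is therefore convex cocompact. We use three standard facts.

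**(A) Coding** [BH, III.H.3]. Give the set of finite and infinite reduced words the compact topology of letterwise convergence. The map $g\mapsto g0$ extends to an equivariant homeomorphism from this set onto $\Gamma0\cup\Lambda$. We thus identify $\Lambda$ with the set of infinite reduced words.

**(B) Hausdorff measure** [S]. We have $\delta>0$, and the $\delta$-dimensional Hausdorff measure on $\Lambda$ is finite and positive on nonempty open subsets of $\Lambda$. Let $m$ be this measure, normalized to have mass one. (If $\Gamma$ does not preserve orientation, apply [S] to its orientation-preserving subgroup, which has the same limit set.)

**(C) Convergence** [K]. Let $X_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. Then $X_n0$ converges almost surely to a point $X_\infty\in\Lambda$, whose law is the unique stationary measure $\nu$.

We also need the usual distortion estimates. Put
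$$
t_w=1-|w^{-1}0|^2=\cosh^{-2}\!\big(\tfrac12\operatorname{dist}(0,w0)\big),
\qquad
m_z(E)=\int_E|\xi-z|^{-2\delta}\,dm(\xi)\quad(z\in\overline{\mathbb D}).
$$
On the circle, $|w'(\xi)|=t_w\,|\xi-w^{-1}0|^{-2}$. Change of variables for Hausdorff measure gives, for Borel $E\subset\Lambda$,
$$
m(wE)=t_w^{\delta}\;m_{w^{-1}0}(E). \tag{1}
$$

There is a constant $K\geq2$ such that, for all words $w$ and letters $y$,
$$
K^{-1}t_w^\delta\le m[w]\le Kt_w^\delta,\qquad
\operatorname{diam}[w]\le Kt_w,\qquad
t_{wy}\ge t_w/K. \tag{2}
$$
Indeed, if $w^{-1}$ begins with the letter $x$, then $[w]=w(\Lambda\setminus[x])$. By (A) and compactness, $\Lambda\setminus[x]$ is at positive distance from $\{g0: g\text{ begins with }x\}$. So $|w'|$ is uniformly comparable to $t_w$ on $\Lambda\setminus[x]$. The first estimate now follows from (1), and the second from the identity $|w\xi-w\eta|^2=|w'(\xi)||w'(\eta)||\xi-\eta|^2$. Both are trivial for $w=e$. The third follows from $\operatorname{dist}(0,wy0)\le\operatorname{dist}(0,w0)+\operatorname{dist}(0,y0)$.

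## 3. The proof

### Harmonic measure has finite rank

**Lemma 3.** *If all words in $\operatorname{supp}\mu$ have length at most $R$, then the harmonic measure $\nu$ has rank at most $\#\{h\in\Gamma:|h|\le R\}$.*

*Proof.* Let $u$ not end in $a^{-1}$ and let $v$ begin with $a$. Then $[uv]=u[v]$, so
$$\nu[uv]=\mathbb P\big(u^{-1}X_\infty\in[v]\big).$$
The walk $u^{-1}X_n$ starts at a word that does not begin with $a$. Let $\tau$ be the first time at which it begins with $a$. This stopping time does not depend on $v$, and it is finite whenever $u^{-1}X_\infty\in[v]$.

If $g$ does not begin with $a$ and $h$ does, then $|g^{-1}h|=|g|+|h|$. Hence the position at time $\tau$ has length at most $R$. By the strong Markov property,
$$
\nu[uv]=\sum_{|h|\le R}\mathbb P\big(\tau<\infty,\ u^{-1}X_\tau=h\big)\;\nu\big(h^{-1}[v]\big). \tag{3}
$$
Each summand is a function of $u$ times a function of $v$. $\square$

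### The geometric kernel has infinite rank

Fix $r\ge1$ and distinct points $\eta_0,\dots,\eta_r\in[b]$.

**Lemma 4.** *There are words $v_0,\dots,v_r$ beginning with $a$ such that the matrix $M=\big(m_{\eta_i}[v_j]\big)_{0\le i,j\le r}$ is invertible.*

*Proof.* Otherwise the vectors $(m_{\eta_i}[v])_i$, for $v$ beginning with $a$, do not span $\mathbb R^{r+1}$. Then for some real $c_0,\dots,c_r$, not all zero, the function
$$f(\xi)=\sum_i c_i\,|\xi-\eta_i|^{-2\delta}$$
has $m$-integral zero over every cylinder in $[a]$. Since $f$ is continuous on $[a]$ and cylinders have positive mass, $f$ vanishes on $[a]$.

Let $F=\{\eta_i:c_i\ne0\}$. The function $f$ is real-analytic on $S^1\setminus F$, and $|f|\to\infty$ at each point of $F$. So $f$ is not identically zero on any component of $S^1\setminus F$, and its zeros are isolated. It therefore cannot vanish on the infinite compact set $[a]\subset S^1\setminus F$. $\square$

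### A definite discrepancy inside every cylinder

**Lemma 5.** *There are $N\geq1$ and $c\in(0,1)$, depending only on $\Gamma$ and $r$, with the following property. If $\nu$ has rank at most $r$ and $\nu[w]>0$, then some reduced word $\hat w$, extending $w$ by at most $N$ letters, satisfies*
$$
\left|\frac{\nu[\hat w]}{\nu[w]}-\frac{m[\hat w]}{m[w]}\right|\ge c .
$$

*Proof.* Choose $\varepsilon\in(0,1)$ such that every matrix entrywise within $2\varepsilon$ of $M$ is invertible. Each function $z\mapsto m_z[v_j]$ is continuous at $\eta_i$, because $\eta_i\notin[a]$. So by (A) there is $L\ge1$ such that, writing $p_i$ for the prefix of $\eta_i$ of length $L$,
$$
\big|m_{g0}[v_j]-M_{ij}\big|\le\varepsilon\quad\text{for all $i,j$ and all $g$ beginning with }p_i. \tag{4}
$$
These choices do not depend on $\nu$ or $w$.

Given $w$, choose letters $y_i$ such that the words $u_i=w\,y_i\,p_i^{-1}$ are reduced. This is possible because at most two letters are excluded for each $i$. Consider the $(r+1)\times(r+1)$ matrices
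$$
P_{ij}=\frac{m[u_iv_j]}{t_{u_i}^\delta},
\qquad
Q_{ij}=\frac{m[w]}{\nu[w]}\cdot\frac{\nu[u_iv_j]}{t_{u_i}^\delta}.
$$
Each $u_i$ ends in $b^{-1}$, so $Q$ is singular by the rank assumption. On the other hand, $P_{ij}=m_{u_i^{-1}0}[v_j]$ by (1), and $u_i^{-1}$ begins with $p_i$. By (4), $P$ is entrywise within $\varepsilon$ of $M$. Hence $|Q_{ij}-P_{ij}|>\varepsilon$ for some $i,j$.

Multiply this inequality by $t_{u_i}^\delta/m[w]$, which is at least $K^{-1-(L+1)\delta}$ by (2). This proves the lemma with
$$\hat w=u_iv_j,\qquad c=\varepsilon K^{-1-(L+1)\delta},\qquad N=L+1+\max_j|v_j|. \qquad\square$$

### Proof of Theorems 2 and 1

Let $\nu$ have rank at most $r$, and suppose $\nu[w]>0$. Consider the probability vectors $p=(\nu[\hat w]/\nu[w])$ and $q=(m[\hat w]/m[w])$, indexed by the extensions $\hat w$ of $w$ by exactly $N$ letters. The cylinder in Lemma 5 is a union of such cylinders, so $\sum|p-q|\ge c$. By Cauchy–Schwarz,
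$$
c^2\le\sum(\sqrt p-\sqrt q)^2\cdot\sum(\sqrt p+\sqrt q)^2=4-4\Big(\sum\sqrt{pq}\Big)^2 .
$$
With $\theta=\sqrt{1-c^2/4}<1$, this says
$$\sum_{\hat w}\sqrt{\nu[\hat w]\,m[\hat w]}\le\theta\sqrt{\nu[w]\,m[w]},$$
which also holds when $\nu[w]=0$. Iterating from the empty word gives
$$
\sum_{|w|=kN}\sqrt{\nu[w]\,m[w]}\le\theta^k\qquad(k\ge0). \tag{5}
$$

Choose $s\in(0,\delta)$ so close to $\delta$ that $\lambda:=\theta K^{N(\delta-s)/2}<1$. This choice depends only on $\Gamma$ and $r$. Call $w$ *light* if $\nu[w]<t_w^s$, and *heavy* otherwise. By (2) we have $t_w\ge K^{-|w|}$, so a light word satisfies
$$\nu[w]<t_w^{\,s-\delta}\,t_w^\delta\le K^{1+|w|(\delta-s)}\,m[w].$$
Together with (5), this yields
$$
\sum_{\substack{|w|=kN\\ w\text{ light}}}\nu[w]
\le K^{(1+kN(\delta-s))/2}\sum_{|w|=kN}\sqrt{\nu[w]\,m[w]}
\le K^{1/2}\lambda^k .
$$
By Borel–Cantelli, $\nu$ gives full measure to $\bigcup_l E_l$, where $E_l$ is the set of points whose prefix of length $kN$ is heavy for every $k\ge l$.

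For each $k\geq l$, the heavy cylinders of length $kN$ cover $E_l$. Their diameters tend to zero uniformly as $k\to\infty$, by (A). By (2),
$$
\sum_{\substack{|w|=kN\\ w\text{ heavy}}}(\operatorname{diam}[w])^s\le K^s\sum_{|w|=kN}\nu[w]=K^s .
$$
So $\dim E_l\le s$ for every $l$, and $\dim\nu\le s<\delta$. This proves Theorem 2. Theorem 1 follows by Lemma 3. $\blacksquare$

## 4. Two remarks

**The García–Lessa hypothesis forces rank one.** Suppose the walk in Lemma 3 jumps from $g$ to $h$ at time $\tau$. Then $g^{-1}a$ is a prefix of the step $g^{-1}h\in\operatorname{supp}\mu$. If only one prefix ends in $a$, this determines $g$. The probability in (3) is then a function of $u$ times $\mu(g^{-1}h)$, for $h$ beginning with $a$. So the theorem of [GL] needs only the case $r=1$ of Theorem 2, in which $M$, $P$ and $Q$ are $2\times2$ matrices.

**Finite extensions.** The proof used only that $\Gamma$ is free, non-abelian and convex cocompact. By Selberg's lemma, every non-elementary convex cocompact Fuchsian group $\widetilde\Gamma$ that is not cocompact contains such a $\Gamma$ with finite index. The two groups have the same limit set.

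Let $\mu$ be a finitely supported probability generating $\widetilde\Gamma$ as a semigroup. Write $X_n=\gamma_n\sigma_n$, with $\gamma_n\in\Gamma$ and $\sigma_n$ in a fixed finite set of coset representatives containing $e$. Then $\gamma_n0\to X_\infty$, and the increments $\gamma_n^{-1}\gamma_{n+1}$ lie in a finite set. Let $\tau$ be the first time at which $u^{-1}\gamma_n$ begins with $a$. Then $u^{-1}X_\tau$ lies in a finite set independent of $u$, and (3) holds with $h$ ranging over that set. Thus $\nu$ has finite rank, and Theorem 2 gives $\dim\nu<\dim\Lambda$ for these groups as well.
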